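\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Setting}[Theorem]{Setting}

\begin{document}

\title[Stable eigenvalues without discrete series]{Stable Eigenvalues of Infinite Multiplicity without Discrete Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kassel and Kobayashi used the discrete series of a symmetric space $X=G/H$ to construct $L^2$-eigenvalues on $\Gamma\backslash X$ that do not move when $\Gamma$ is deformed. Kobayashi conjectured that infinitely many such stable eigenvalues exist only if $X$ has discrete series. We disprove this for the group manifold $X=\mathrm{SO}_0(n,1)$ for every odd $n\geq3$, and in particular for $\mathrm{PSL}(2,\mathbb C)$. We construct compact quotients with Zariski dense deformations on which an explicit infinite sequence of eigenvalues survives every small deformation, each with infinite multiplicity. The eigenfunctions are Poincar\'e series attached to rigid totally geodesic cycles. We also give a closed locally symmetric manifold whose only $L^2$-eigenfunctions are the constants.
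\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/H$ be a reductive symmetric space and $\mathbb D(X)$ its commutative algebra of invariant differential operators. This algebra contains the pseudo-Riemannian Laplacian $\square$. A discrete subgroup $\Gamma\subset G$ is a \emph{discontinuous group} for $X$ if its action on $X$ is properly discontinuous and free. Then $\mathbb D(X)$ acts on the manifold $X_\Gamma:=\Gamma\backslash X$. For a character $\chi$ of $\mathbb D(X)$ we set
\[
\mathcal N_{X_\Gamma}(\chi):=\dim\big\{f\in L^2(X_\Gamma)\mid Df=\chi(D)f\text{ weakly for all }D\in\mathbb D(X)\big\},
\]
and we call $\chi$ an \emph{$L^2$-eigenvalue} if this number is positive. It is \emph{stable} if it is an $L^2$-eigenvalue of $X_{\varphi(\Gamma)}$ for all $\varphi\in\operatorname{Hom}(\Gamma,G)$ near the inclusion. Its \emph{stable multiplicity}, introduced in \cite{Kan21}, is the supremum over neighborhoods $W$ of the inclusion of $\min_{\varphi\in W}\mathcal N_{X_{\varphi(\Gamma)}}(\chi)$.

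A closed hyperbolic surface has no stable eigenvalue other than $0$ (Wolpert \cite{Wol94}). Kassel--Kobayashi \cite{KK16} found that an indefinite metric allows infinitely many. Their eigenfunctions are $\Gamma$-averages of functions in the discrete series of $X$, which exists exactly when $\operatorname{rank}G/H=\operatorname{rank}K/(K\cap H)$ for a compatible maximal compact subgroup $K$ \cite{FJ80,MO84}. Kannaka \cite{Kan21} proved that the stable multiplicities of these eigenvalues are unbounded on closed anti-de Sitter $3$-manifolds, and left open whether they are finite.

A second construction of eigenfunctions applies to \emph{standard} quotients, for which $\Gamma$ lies in a reductive subgroup acting properly on $X$. It is due to Kassel--Kobayashi \cite{KK25} and Mehdi--Olbrich \cite{MO26}, and it can give infinite multiplicities. It does not need discrete series, but it does not apply after a Zariski dense deformation of $\Gamma$; see \cite{KanKob25} for such deformations. As observed in \cite[Section~1.3]{MO26}, these have been the only two known sources of eigenfunctions. Kobayashi conjectured that stability requires the first.

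\begin{Conjecture}[{Kobayashi \cite[Section~5]{Kob22}}]\label{conj}
Let $\Gamma$ be a finitely generated discontinuous group for $X$ that has non-trivial continuous deformations, and whose small deformations still act properly discontinuously. Then $X_\Gamma$ has infinitely many stable $L^2$-eigenvalues if and only if $X$ has discrete series.
\end{Conjecture}

The case of interest is that of irreducible $X$, since in a product a rigid factor contributes stable eigenvalues for a trivial reason. We consider the irreducible spaces
\[
X=G_0:=\mathrm{SO}_0(n,1),\qquad G=G_0\times G_0,\qquad (g_1,g_2)x=g_1xg_2^{-1},
\]
with the metric $\frac12\operatorname{tr}(ZZ')$ on the Lie algebra $\mathfrak g_0$. Here $\mathbb D(X)$ is the center of the enveloping algebra $U(\mathfrak g_0)$, and $\square$ is the Casimir operator. For odd $n$ there is no discrete series. We prove:

\begin{Theorem}\label{main}
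Let $n\geq3$ be odd and $X=\mathrm{SO}_0(n,1)$. There exist a cocompact discontinuous group $\Gamma$ for $X$, a neighborhood $W\subset\operatorname{Hom}(\Gamma,G)$ of the inclusion, and characters $\chi_m$ $(m\geq m_0)$ of $\mathbb D(X)$ with
\[
\chi_m(\square)=\tfrac{n-1}{2}\,m\big(m+\tfrac{n+1}{2}\big),
\]
such that the following hold.
\begin{enumerate}
\item Every $\varphi\in W$ is injective, and $\varphi(\Gamma)$ is a cocompact discontinuous group for $X$.
\item $\mathcal N_{X_{\varphi(\Gamma)}}(\chi_m)=\infty$ for all $\varphi\in W$ and all $m\geq m_0$.
\item $\Gamma$ can be deformed continuously within $W$ into a Zariski dense subgroup of $G$.
\end{enumerate}
In particular, the ``only if'' part of Conjecture~\ref{conj} is false. For $n=5$ the group $\Gamma$ can be chosen torsion-free.
\end{Theorem}

\begin{Remark}\quad
\begin{enumerate}
\item For $n=3$ we have $X\cong\mathrm{PSL}(2,\mathbb C)$, and the eigenvalues are $m(m+2)$. The manifolds $X_{\varphi(\Gamma)}$ are compact complex threefolds of the kind studied by Ghys \cite{Ghy95}.
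\item To our knowledge, these are the first non-constant $L^2$-eigenfunctions constructed on Zariski dense compact quotients of an irreducible non-Riemannian space without discrete series.
\item For $n\neq5$ our groups contain torsion, although they act freely. We do not determine all stable eigenvalues, and we make no claim about the ``if'' part of the conjecture.
\end{enumerate}
\end{Remark}

The stable eigenvalues come from totally geodesic cycles in a hyperbolic orbifold. For a subgroup $\Delta\subset G_0$ and a homomorphism $\rho\colon\Delta\to G_0$, write $\Delta^\rho:=\{(\gamma,\rho(\gamma))\mid\gamma\in\Delta\}$.

\begin{Setting}\label{setting}
Let $n\geq3$, of either parity.
\begin{itemize}
\item $\Delta$ is a cocompact lattice in $G_0$, and $\rho_0\colon\Delta\to G_0$ is a homomorphism with finite image such that $\Gamma:=\Delta^{\rho_0}$ acts freely on $X$.
\item $\mathbb H^k\subset\mathbb H^n$ is a totally geodesic subspace with $n/2<k<n$. Its stabilizer $\Delta'$ in $\Delta$ acts cocompactly on it and preserves the orientation of its normal bundle.
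\item $H^1(\Delta',\mathfrak g_0)=0$, where $\Delta'$ acts by $\operatorname{Ad}\circ\rho_0$.
\end{itemize}
\end{Setting}

\begin{Theorem}\label{criterion}
In Setting~\ref{setting}, assertions $(1)$ and $(2)$ of Theorem~\ref{main} hold for some $W$ and $m_0$, with characters satisfying $\chi_m(\square)=(n-k)\,m(m+k)$.
\end{Theorem}

Poincar\'e series attached to cycles in Riemannian locally symmetric spaces are known; see in particular Tong--Wang \cite{TW89}. The idea of letting one term dominate the series is taken from \cite{KK16,Kan21}. What we add is a twist of the series by $\rho$, which we test against an operator of rank one. The twist then enters only through unitary operators, so a single inequality proves non-vanishing for all $\rho$ and for an infinite-dimensional space of vectors.

Without discrete series the opposite extreme also occurs. Kassel--Kobayashi \cite[Questions~1.1(a)]{KK25} ask about the existence of $L^2$-eigenvalues, for instance on compact quotients. The constants always provide one, and a variant of an example in \cite{MO26} shows that there may be no other.

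\begin{Theorem}\label{none}
For some $r\geq2$, the group manifold $X=\mathrm{SL}(3,\mathbb C)^r$ has a compact standard quotient on which every $L^2$-eigenfunction of $\square$ is constant.
\end{Theorem}

Section~\ref{prelim} describes the functions to be averaged and the small deformations of $\Gamma$. Theorem~\ref{criterion} is proved in Section~\ref{poincare}. In Section~\ref{lattices} we construct lattices that fit Setting~\ref{setting} and deduce Theorem~\ref{main}. Section~\ref{last} proves Theorem~\ref{none}.

\section{Preliminaries about totally geodesic subspaces and deformations}\label{prelim}

Let $e_0,\dots,e_n$ be the standard basis of $\mathbb R^{n,1}$, with $e_0$ timelike. Put $o=e_0\in\mathbb H^n$, and let $K_0=\mathrm{SO}(n)$ be its stabilizer. For $g\in G_0$ set $\|g\|=d(o,go)$. This function is subadditive, and $\|g^{-1}\|=\|g\|$.

\subsection{Coordinates}
Put $c=n-k$, so that $1\leq c<k$. Let
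\[
u_0=e_{k+1}\wedge\dots\wedge e_n,\qquad Y=G_0u_0\subset\textstyle\bigwedge^c\mathbb R^{n,1}.
\]
A point $u\in Y$ is an oriented spacelike $c$-plane. Its orthogonal complement cuts out a $k$-dimensional subspace $\mathbb H_u\subset\mathbb H^n$, and we write $\mathbb H^k=\mathbb H_{u_0}$. Set $t(u)=d(o,\mathbb H_u)$. Then
\begin{equation}\label{triangle}
t(gu)\geq t(u)-\|g\|\qquad(g\in G_0).
\end{equation}

Let $a_s$ be the boost with $a_se_n=(\cosh s)e_n+(\sinh s)e_0$. Every point of $Y$ has the form $u=ga_su_0$ with $g\in K_0$ and $s\in\mathbb R$, and then $t(u)=|s|$. In these coordinates the invariant measure is $|\sinh s|^{c-1}\cosh^ks\,ds\,dg$. The component of $u$ in $\bigwedge^c\mathbb R^n$ is $(\cosh s)\,gu_0$. Its squared norm $Q(u)=\cosh^2t(u)$ is the restriction to $Y$ of a quadratic form.

For $1\leq j\leq c$ put $\zeta_j=e_{k+j}+\sqrt{-1}\,e_j$, and define
\[
p(u)=\langle u,\zeta_1\wedge\dots\wedge\zeta_c\rangle,
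\]
where the pairing is complex bilinear. Then
\begin{equation}\label{p}
p(u_0)=1,\qquad p(ga_su_0)=(\cosh s)\,p(gu_0),\qquad|p(gu_0)|\leq1\qquad(g\in K_0).
\end{equation}
The last bound is Hadamard's inequality.

\subsection{Square-integrable eigenfunctions}
Let $\pi$ be the representation $\pi(g)v(u)=v(g^{-1}u)$ of $G_0$ on $L^2(Y)$. For $m\geq1$ set
\[
\psi_m=p^{m+1}Q^{-(2m+k+1)/2}.
\]
These are functions of Flensted-Jensen type \cite{FJ80}. We verify directly the properties that we need. Let $V_m$ be the closed span of the translates of $\psi_m$.

\begin{Proposition}\label{rep}\quad
\begin{enumerate}
\item $\psi_m(u_0)=1$ and $|\psi_m|\leq(\cosh t)^{-(m+k)}$.
\item $V_m$ is an irreducible subrepresentation of $L^2(Y)$, on which the Casimir operator acts by $c\,m(m+k)$.
\item For each $K_0$-finite $v\in V_m$ there is $C_v$ such that $|v|\leq C_v(\cosh t)^{-(m+k)}$.
\end{enumerate}
\end{Proposition}

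\begin{proof}
Assertion (1) follows from \eqref{p}. Write $\ell=m+1$ and $a=2\ell+k-1$, so that $\psi_m=p^\ell Q^{-a/2}$. An element of $U(\mathfrak g_0)\psi_m$ is a sum of terms $P\,Q^{-a/2-j}$, where $P$ is a homogeneous polynomial of degree $\ell+2j$. The squared Euclidean norm of $u\in Y$ is at most $2Q(u)$, so each term is $O((\cosh t)^{-(m+k)})$. Since $2(m+k)>n-1$, all these functions are square-integrable. Thus $\psi_m$ is a smooth vector, and (3) will follow from (2).

The $\zeta_j$ span an isotropic subspace and $2c<n$. Hence $p^\ell$ is a highest weight vector of weight $(\ell,\dots,\ell,0,\dots,0)$, with $c$ entries $\ell$, both for $\mathfrak{so}(n+1,\mathbb C)$ and for $\mathfrak{so}(n,\mathbb C)$. The Casimir operator $\Omega$ of $G_0$ therefore multiplies it by
\[
\sum_{i=1}^c\ell(\ell+n+1-2i)=c\ell(\ell+k).
\]
On a function $h(s)$, the operator $\Omega$ acts as the Laplacian of $\mathbb H^n$ acts on functions of the distance to $\mathbb H^k$. This gives $h''+((c-1)\coth s+k\tanh s)h'$. In the Leibniz formula for $\Omega(p^\ell h)$, only the radial direction contributes a cross term, and $\partial_sp=(\tanh s)p$. So for $s\neq0$,
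\begin{equation}\label{ode}
\Omega(p^\ell h)=p^\ell\Big(h''+\big((c-1)\coth s+(a+1)\tanh s\big)h'+c\ell(\ell+k)h\Big).
\end{equation}
For $h=\cosh^{-a}s$, the terms containing $h''$ and $h'$ add up to $-ach$. Hence $\Omega\psi_m=\lambda\psi_m$ with $\lambda=c\ell(\ell+k)-ac=c\,m(m+k)$.

Let $T$ be a bounded $G_0$-endomorphism of $V_m$. Then $T\psi_m$ is smooth, it satisfies $\Omega T\psi_m=\lambda T\psi_m$, and it is either zero or a highest weight vector for $K_0$ of the above weight.

This $K_0$-type contains exactly one line fixed by $\mathrm{SO}(k)$. Indeed, by the interlacing rule, each of the $c$ restrictions from $\mathrm{SO}(n)$ down to $\mathrm{SO}(k)$ removes at most one nonzero entry of the highest weight. So only one chain ends at the trivial representation. Since $\mathrm{SO}(k)$ fixes $a_su_0$, we obtain $T\psi_m=p^\ell h(s)$ for some function $h$.

On each half-line, $h$ satisfies the eigenvalue equation given by \eqref{ode}. Its solutions are spanned by
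\[
\cosh^{-a}s\qquad\text{and}\qquad\cosh^{-a}s\int^s|\sinh\sigma|^{1-c}\cosh^{a-1}\sigma\,d\sigma.
\]
The second solution has size $e^{-c|s|}$ at infinity. Its product with $p^\ell$ is not square-integrable, because $2(\ell-c)+n-1>0$. Using continuity at $s=0$, we conclude that $T\psi_m$ is a multiple of $\psi_m$. As $\psi_m$ is cyclic, $T$ is scalar, and $V_m$ is irreducible.
\end{proof}

We denote the infinitesimal character of $V_m$ by $\chi_m$.

\begin{Lemma}\label{fixed}
For every finite subgroup $F\subset K_0$, the space of $K_0$-finite, $F$-fixed vectors in $V_m$ is infinite-dimensional.
\end{Lemma}

\begin{proof}
Choose $g_i\in G_0$ such that $g_io$ tends to a boundary point that no non-trivial element of $F$ fixes. Then $\|g_i^{-1}fg_i\|\to\infty$ for all $f\in F\setminus\{1\}$. Let $E$ be the orthogonal projection onto $V_m^F$. Matrix coefficients of $V_m$ vanish at infinity \cite{HM79}. Hence $\pi(g_i)\psi_m\to0$ weakly, while
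\[
\|E\pi(g_i)\psi_m\|^2=\frac1{\#F}\sum_{f\in F}\langle\pi(g_i^{-1}fg_i)\psi_m,\psi_m\rangle\longrightarrow\frac{\|\psi_m\|^2}{\#F}.
\]
So $E$ has infinite rank. It preserves the dense subspace of $K_0$-finite vectors, and the lemma follows.
\end{proof}

\subsection{Small deformations}
From here to the end of Section~\ref{poincare} we work in Setting~\ref{setting}. The $\Delta$-translates of $\mathbb H^k$ form a locally finite family, so some point of $\mathbb H^k$ lies on no other translate. After conjugating $\Gamma$ in $G$, we may therefore assume that $\mathbb H^k=\mathbb H_{u_0}$, that $\rho_0(\Delta)\subset K_0$, and that
\begin{equation}\label{generic}
t_\gamma:=t(\gamma^{-1}u_0)=d(\gamma o,\mathbb H^k)>0\qquad\text{for all }\gamma\in\Delta\setminus\Delta'.
\end{equation}
By the assumption on orientation, $\Delta'$ fixes $u_0$.

\begin{Fact}[Weil \cite{Wei64}]\label{weil}
Let $\Pi$ be a finitely generated group and $\tau\colon\Pi\to G_0$ a homomorphism with $H^1(\Pi,\mathfrak g_0)=0$ for the action $\operatorname{Ad}\circ\tau$. Then the conjugates of $\tau$ by the elements of any identity neighborhood of $G_0$ form a neighborhood of $\tau$. The hypothesis holds if $\Pi$ is finite, and also if $n\geq3$ and $\tau$ is the inclusion of a cocompact lattice.
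\end{Fact}

The stability of properness in the next lemma is known \cite{Ghy95,Kob98}. We include the short argument.

\begin{Lemma}\label{deform}
There is a neighborhood $W\subset\operatorname{Hom}(\Gamma,G)$ of the inclusion with the following property. Under the identification $\Gamma\cong\Delta$, each $\varphi\in W$ is conjugate to a map $\gamma\mapsto(\gamma,\rho(\gamma))$ such that
\begin{equation}\label{rho}
\rho|_{\Delta'}=\rho_0|_{\Delta'},\qquad\|\rho(\gamma)\|\leq\tfrac12\|\gamma\|+1\quad(\gamma\in\Delta),
\end{equation}
and $\Delta^\rho$ is a cocompact discontinuous group for $X$.
\end{Lemma}

\begin{proof}
Apply Fact~\ref{weil} to the inclusion of $\Delta$ and to $\rho_0|_{\Delta'}$. It reduces us to maps $(\gamma,\rho(\gamma))$ with $\rho$ as close to $\rho_0$ as we wish and equal to $\rho_0$ on $\Delta'$. Then $\|\rho(\gamma)\|$ is small on a finite generating set. The word length of $\gamma$ is bounded by an affine function of $\|\gamma\|$, so \eqref{rho} follows.

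The bound $\|\gamma x\rho(\gamma)^{-1}\|\geq\frac12\|\gamma\|-1-\|x\|$ gives proper discontinuity.

For cocompactness, suppose that $\Delta o$ is $D_0$-dense in $\mathbb H^n$. Given $x$, choose $\gamma$ with $\|\gamma x\|\leq D_0$. Then
\[
\|\gamma x\rho(\gamma)^{-1}\|\leq D_0+\tfrac12(\|x\|+D_0)+1.
\]
Hence a point of minimal norm in an orbit has norm at most $3D_0+2$.

Finally, if $(\gamma,\rho(\gamma))$ has a fixed point, then $\gamma$ has finite order and is conjugate to $\rho(\gamma)$. The group $\Delta$ has finitely many conjugacy classes of elements of finite order. By Fact~\ref{weil}, for $W$ small enough, $\rho(\gamma)$ is conjugate to $\rho_0(\gamma)$ for all such $\gamma$. Since $\Delta^{\rho_0}$ acts freely, $\gamma=1$.
\end{proof}

\section{Proof of Theorem~\ref{criterion}}\label{poincare}

The number $t_\gamma$ depends only on the coset $\Delta'\gamma$. Since $\Delta'$ acts cocompactly on $\mathbb H^k$, there is a constant $D_1$ such that every coset has a representative with
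\begin{equation}\label{repr}
\|\gamma\|\leq t_\gamma+D_1.
\end{equation}
Moreover, $\sum_{\gamma\in\Delta}e^{-s\|\gamma\|}<\infty$ for $s>n-1$. By \eqref{generic} and dominated convergence, we can thus choose $m_0\geq1$ such that
\begin{equation}\label{m0}
m_0+k>2(n-1),\qquad\sum_{\gamma\in\Delta'\backslash\Delta,\ \gamma\notin\Delta'}(\cosh t_\gamma)^{-(m_0+k)}<1.
\end{equation}
This choice does not involve $\rho$.

Let $\mathcal V_m$ be the space of $K_0$-finite vectors of $V_m$ fixed by $\rho_0(\Delta')$. For $v\in\mathcal V_m$ and $\rho$ as in \eqref{rho}, define the Poincar\'e series
\begin{equation}\label{series}
f_v^\rho(x)=\sum_{\gamma\in\Delta'\backslash\Delta}v\big(\rho(\gamma)x^{-1}\gamma^{-1}u_0\big)\qquad(x\in X).
\end{equation}
Each term depends only on the coset, because $\Delta'$ fixes $u_0$ and $\rho(\Delta')$ fixes $v$.

\begin{Proposition}\label{key}
Let $m\geq m_0$, and let $\rho$ satisfy \eqref{rho}.
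\begin{enumerate}
\item The series \eqref{series} converges absolutely and locally uniformly. Its sum is $\Delta^\rho$-invariant and is a weak joint eigenfunction of $\mathbb D(X)$ with eigenvalue $\chi_m$.
\item The linear map $v\mapsto f_v^\rho$ is injective on $\mathcal V_m$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Take representatives as in \eqref{repr}. By \eqref{triangle} and \eqref{rho},
\[
t\big(\rho(\gamma)x^{-1}\gamma^{-1}u_0\big)\geq t_\gamma-\|x\|-\|\rho(\gamma)\|\geq\tfrac12\|\gamma\|-\|x\|-D_1-1.
\]
Convergence now follows from Proposition~\ref{rep}(3) and the first inequality of \eqref{m0}.

Replacing $x$ by $\delta x\rho(\delta)^{-1}$, where $\delta\in\Delta$, turns the term of $\gamma$ into the term of $\gamma\delta$. So the sum is invariant. The term of $\gamma$ can be written as
\begin{equation}\label{term}
x\longmapsto\big(\pi(x)\,\pi(\rho(\gamma))^{-1}v\big)(\gamma^{-1}u_0).
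\end{equation}
The center of $U(\mathfrak g_0)$ acts on this function by $\chi_m$. This passes to the sum in the sense of distributions.

(2) Let $v\neq0$. Choose a finite set of $K_0$-types that includes those occurring in $v$ and $\psi_m$. Let $V'\subset V_m$ be the sum of the corresponding isotypic components. It is finite-dimensional, since irreducible unitary representations are admissible.

Consider the functions $\phi\in C_c^\infty(G_0)$ that transform on both sides under these $K_0$-types. The operators $\pi(\phi)$ on $V_m$ vanish on the orthogonal complement of $V'$. They form an algebra that acts irreducibly on $V'$, because $V_m$ is irreducible. By Burnside's theorem, there is $\phi\in C_c^\infty(G_0)$ such that
\[
\pi(\phi)w=\langle w,v\rangle\,\psi_m\qquad\text{for all }w\in V_m.
\]
Integrating \eqref{term} against $\phi$ and summing over the cosets, we get
\[
\int_X\phi(x)f_v^\rho(x)\,dx=\sum_{\gamma\in\Delta'\backslash\Delta}\big\langle\pi(\rho(\gamma))^{-1}v,v\big\rangle\,\psi_m(\gamma^{-1}u_0).
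\]
The trivial coset contributes $\|v\|^2$. As $\pi$ is unitary, Proposition~\ref{rep}(1) bounds the modulus of every other term by $\|v\|^2(\cosh t_\gamma)^{-(m+k)}$. By \eqref{m0} the integral is nonzero, so $f_v^\rho\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Take $W$ as in Lemma~\ref{deform}; this gives assertion (1). Conjugation in $G$ does not change multiplicities, so we may assume that $\varphi(\Gamma)=\Delta^\rho$ with $\rho$ as in \eqref{rho}. The functions $f_v^\rho$ are continuous on the compact manifold $\Delta^\rho\backslash X$, hence square-integrable. By Proposition~\ref{key} and Lemma~\ref{fixed},
\[
\mathcal N_{\Delta^\rho\backslash X}(\chi_m)\geq\dim\mathcal V_m=\infty\qquad(m\geq m_0).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{lattices}

Let $n\geq3$ be odd and $k=(n+1)/2$. We need a lattice that is rigid along a cycle and flexible away from it. The flexibility will come from a free quotient. We obtain it from disjoint arithmetic hyperplanes, following the ideas of Millson \cite{Mil76} and Lubotzky \cite{Lub96}.

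\subsection{Arithmetic data}
Let $\omega=(1+\sqrt5)/2$ and $\mathcal O=\mathbb Z[\omega]$. Let $M_k$ be a free $\mathcal O$-module with an $\mathcal O$-valued symmetric bilinear form of signature $(k,1)$ whose Galois conjugate is positive definite. Form the orthogonal sum
\[
M=M_k\oplus\mathcal Oe_{k+1}\oplus\dots\oplus\mathcal Oe_n,\qquad\langle e_j,e_j\rangle=1,
\]
and regard it as a subset of $\mathbb R^{n,1}$. Let $\Lambda$ be the group of isometries of $M$ that preserve $\mathbb H^n$. It acts properly and cocompactly on $\mathbb H^n$. The corresponding group $\Lambda_k$ of $M_k$ is a subgroup of $\Lambda$, and it acts cocompactly on $\mathbb H^k$.

\begin{Fact}[Bugaenko \cite{Bug84}]\label{bug}
For the form $-\omega x_0^2+x_1^2+\dots+x_k^2$ with $2\leq k\leq7$, the group $\Lambda_k$ has a subgroup of finite index generated by the reflections in the facets of a compact polyhedron.
\end{Fact}

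We now choose $M_k$, a subgroup $S\subset\Lambda\cap G_0$, a finite group $\Phi\subset S$, and a homomorphism $\theta\colon\Phi\to K_0$.

\medskip\noindent\emph{Case A: $n\leq13$.} We take $\Phi=\{1\}$, and we let $S$ be a subgroup of finite index in $\Lambda_k$ with $H^1(S,\mathbb R)=0$.

For $n\neq5$, let $S$ be the rotation subgroup of the reflection group in Fact~\ref{bug}. It is generated by products of reflections in adjacent facets, and these have finite order.

For $n=5$, let $M_3$ be the root lattice of the Coxeter group $[5,3,5]$. Its Gram matrix is tridiagonal, with diagonal entries $2$ and off-diagonal entries $-\omega,-1,-\omega$. The conjugate matrix is positive definite. Let $S\subset[5,3,5]$ be the fundamental group of the Seifert--Weber dodecahedral space \cite{WS33}. It is torsion-free, and its abelianization is $(\mathbb Z/5)^3$.

\medskip\noindent\emph{Case B: $n\geq15$.} Take any $M_k$, and put $d=n-k-1=(n-3)/2\geq6$. Let $S=\Phi$ be the group of changes of an even number of signs among $e_{k+1},\dots,e_{n-1}$. Let $\epsilon_1,\dots,\epsilon_d$ be its coordinate characters. Define $\theta$ as the sum of the following $2d+3=n$ characters:
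\[
\epsilon_i,\quad\epsilon_i\epsilon_{i+1}\quad(i\in\mathbb Z/d),\qquad\epsilon_1\epsilon_2\epsilon_3,\quad\epsilon_1\epsilon_2\epsilon_5,\quad\epsilon_3\epsilon_5.
\]
Their product is trivial, so $\theta(\Phi)\subset K_0$. Two sets of indices define the same character only if they are equal or complementary. Hence the listed characters are distinct and non-trivial. Since $\mathfrak g_0\cong\bigwedge^2\mathbb R^{n,1}$, it follows that
\begin{equation}\label{nofixed}
\mathfrak g_0^{\theta(\Phi)}=0.
\end{equation}
If $\phi\in\Phi$ is non-trivial, then some $\epsilon_i\epsilon_{i+1}$ or $\epsilon_1\epsilon_2\epsilon_3$ takes the value $-1$ at $\phi$. So $\theta(\phi)$ has more eigenvalues $-1$ than $\phi$ has. Taking traces on $\mathbb R^{n,1}$,
\begin{equation}\label{trace}
\operatorname{tr}\theta(\phi)<\operatorname{tr}\phi\qquad(\phi\in\Phi\setminus\{1\}).
\end{equation}

\subsection{A chamber with disjoint walls}
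Put
\[
\mathcal X=\{y\in M\mid\langle y,y\rangle=1,\ y\equiv e_n\bmod2M\},\qquad\Lambda'=\{\gamma\in\Lambda\mid\gamma e_n\in\mathcal X\}.
\]
The subgroup $\Lambda'$ has finite index in $\Lambda$ and preserves $\mathcal X$. It contains the reflection $\sigma_y$ in $y^\perp$ for each $y\in\mathcal X$.

Let $y,y'\in\mathcal X$ with $y'\neq\pm y$. Then $\langle y,y'\rangle\equiv1\bmod2$, so $\langle y,y'\rangle$ is a nonzero algebraic integer. Its conjugate has modulus less than $1$ by the Cauchy--Schwarz inequality. Hence $|\langle y,y'\rangle|>1$. The hyperplanes $y^\perp\cap\mathbb H^n$ are therefore pairwise disjoint, and they form a locally finite family.

Let $R$ be the group generated by the $\sigma_y$. Let $C$ be its closed chamber that has $e_n$ as an inward normal. Let $\mathcal W\subset\mathcal X$ be the set of inward normals of $C$, and $A$ the stabilizer of $C$ in $\Lambda'$. Then
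\[
\Lambda'=R\rtimes A,
\]
and $R$ is the free product of the groups $\langle\sigma_y\rangle$ for $y\in\mathcal W$. For $y\in\mathcal W$, the stabilizer $A_y$ of $y$ in $\Lambda'$ lies in $A$ and acts cocompactly on the wall $y^\perp\cap\mathbb H^n$. In particular, $S$ and $\Lambda_k$ lie in $A_{e_n}$.

\begin{Lemma}\label{walls}
There exist $y_1,y_2\in\mathcal W$ such that the numbers $1$, $\langle y_1,e_n\rangle$, $\langle y_2,e_n\rangle$ are distinct, and $\langle y_i,e_j\rangle\neq0$ for $i=1,2$ and $k<j<n$.
\end{Lemma}

\begin{proof}
The lattice $\Lambda'$ preserves no hyperplane, so $\mathcal W$ contains some $y\neq e_n$. The projection of $e_n$ to $y^\perp$ is timelike. Hence $\langle ae_n,e_n\rangle$ is unbounded as $a$ runs over $A_y$. This gives $y_1,y_2\in\mathcal W$ with the first property.

Their projections to $e_n^\perp$ are nonzero. By the Borel density theorem, suitable elements of $A_{e_n}$ move these projections off the finitely many hyperplanes $e_j^\perp$. Such elements do not change $\langle y_i,e_n\rangle$.
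\end{proof}

\subsection{The lattice}
Fix an integer $b>2(n+1)$ so large that the three numbers in Lemma~\ref{walls} are distinct modulo $b$, and $2\langle y_i,e_j\rangle\not\equiv0\bmod b$ for $i=1,2$ and $k<j<n$. Let $N$ be a normal subgroup of finite index in $\Lambda$ contained in the principal congruence subgroup of level $b$. Then $N$ is torsion-free and lies in $G_0$.

For $n=5$ we choose $N$ more carefully. Geometrically finite subgroups of $\Lambda$ are separable \cite{BHW11}. Applying this to the subgroups of finite index in $S$, we see that the closure $\overline S$ of $S$ in the profinite completion $\widehat\Lambda$ is isomorphic to $\widehat S$. The fundamental group of a closed hyperbolic $3$-manifold is good in the sense of Serre, by the work of Agol and Wise (see \cite{AFW15}). So $\widehat S$ has finite cohomological dimension and is torsion-free.

The non-trivial torsion elements of $\Lambda$ lie in finitely many conjugacy classes of $\widehat\Lambda$. These classes are compact and disjoint from $\overline S$. For $n=5$ we can therefore choose $N$ so that
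\begin{equation}\label{tf}
SN\text{ is torsion-free.}
\end{equation}

Let $R^+$ be the subgroup of elements of even length in $R$. Define
\[
A_1=S\,(A\cap N),\qquad\Delta=R^+\rtimes A_1.
\]
The group $\Delta$ has finite index in $\Lambda$ and lies in $G_0$, so it is a cocompact lattice of $G_0$. There is a homomorphism $\epsilon\colon A_1\to\Phi$ determined by
\[
ae_j\equiv\epsilon(a)e_j\bmod bM\qquad(k<j\leq n).
\]
We extend it to $R\rtimes A_1$ by letting it be trivial on $R$, and we set $\rho_0=\theta\circ\epsilon|_\Delta$.

\begin{Lemma}\label{free}
Let $F_2$ be the free group on $z_1,z_2$. There is a surjective homomorphism $q\colon\Delta\to\Phi*F_2$ whose composition with the projection onto $\Phi$ is $\epsilon$.
\end{Lemma}

\begin{proof}
For $a\in A_1$, $y\in M$ and $k<j\leq n$, we have $\langle ay,e_j\rangle\equiv\langle y,\epsilon(a)e_j\rangle\bmod b$. Also $\epsilon(a)e_n=e_n$. By the choice of $b$, the vectors $e_n,y_1,y_2$ lie in distinct $A_1$-orbits, and $ay_i=y_i$ implies $\epsilon(a)=1$.

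Let $\tau$ be the involution of $\Phi*F_2$ that fixes $\Phi$ and inverts $z_1$ and $z_2$. Define $q\colon R\rtimes A_1\to(\Phi*F_2)\rtimes\langle\tau\rangle$ by
\[
q(a)=\epsilon(a),\qquad q(\sigma_{ay_i})=\epsilon(a)\,z_i\tau\,\epsilon(a)^{-1}\qquad(a\in A_1,\ i=1,2),
\]
and by $q(\sigma_y)=\tau$ for all other $y\in\mathcal W$. By the first paragraph, this is well defined. The images of the reflections are involutions and depend $A_1$-equivariantly on the wall, so $q$ is a homomorphism. It maps $\Delta$ into $\Phi*F_2$. It is the identity on $\Phi$, and it sends $\sigma_{y_i}\sigma_{e_n}$ to $z_i$.
\end{proof}

\begin{Lemma}\label{check}
The data $\Delta$, $\rho_0$ and $\mathbb H^k$ satisfy the conditions of Setting~\ref{setting}. If $n=5$, then $\Delta$ is torsion-free.
\end{Lemma}

\begin{proof}
\emph{The stabilizer.} The group $\Delta'$ contains $\Lambda_k\cap N$, so it acts cocompactly on $\mathbb H^k$. Let $\gamma\in\Delta'$. The hyperplanes orthogonal to $e_n$ and to $\gamma e_n$ both contain $\mathbb H^k$, so $\gamma e_n=\pm e_n$. The minus sign would give $\gamma\in\sigma_{e_n}A$, which is impossible in $R^+\rtimes A_1$. Hence $\gamma\in A_1$.

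The element $\gamma$ permutes the unit vectors of $\mathcal Oe_{k+1}\oplus\dots\oplus\mathcal Oe_n$. These are the $\pm e_j$, because a nonzero square in $\mathcal O$ has trace at least $2$. So the congruence defining $\epsilon$ becomes the equality $\gamma e_j=\epsilon(\gamma)e_j$. Therefore $\Delta'$ preserves the normal orientation, and $\Phi$ is central in $\Delta'$.

\emph{Cohomology.} In Case A, $\rho_0$ is trivial and $S$ has finite index in $\Delta'$. Thus $H^1(\Delta',\mathfrak g_0)$ embeds in $H^1(S,\mathbb R)\otimes\mathfrak g_0=0$. In Case B, $\Phi$ is a finite normal subgroup of $\Delta'$. Hence
\[
H^1(\Delta',\mathfrak g_0)=H^1\big(\Delta'/\Phi,\mathfrak g_0^{\theta(\Phi)}\big)=0
\]
by \eqref{nofixed}.

\emph{Torsion and freeness.} Let $\gamma\in\Delta$ be a non-trivial element of finite order. It fixes a point of $\mathbb H^n$, so some $R$-conjugate $a$ of $\gamma$ fixes a point of $C$. We have $a\in\Delta$ and $\epsilon(a)=\epsilon(\gamma)$. The chamber $aC$ contains the fixed point, so it is $C$ or $\sigma_yC$ for some $y\in\mathcal W$. Since the $R$-component of $a$ has even length, $a\in A_1\subset SN$. For $n=5$ this contradicts \eqref{tf}.

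It remains to show that $\gamma$ is not conjugate to $\rho_0(\gamma)$. This is clear in Case A. In Case B, put $\phi=\epsilon(a)$, so that $a\in\phi N$. As $N$ is torsion-free, we have $\phi\neq1$ and $a^2=1$. The traces of $a$ and $\phi$ are rational integers of modulus at most $n+1$, and they are congruent modulo $b$. So they are equal, and \eqref{trace} gives
\[
\operatorname{tr}\rho_0(\gamma)=\operatorname{tr}\theta(\phi)<\operatorname{tr}\phi=\operatorname{tr}\gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma=\Delta^{\rho_0}$. Assertions (1) and (2), and the statement about $n=5$, follow from Lemma~\ref{check} and Theorem~\ref{criterion}.

For $g_1,g_2\in G_0$, let $\rho_{g_1,g_2}$ be the composition of $q$ with the homomorphism $\Phi*F_2\to G_0$ that equals $\theta$ on $\Phi$ and sends $z_i$ to $g_i$. It depends continuously on $(g_1,g_2)$, and $\rho_{1,1}=\rho_0$. There are pairs $(g_1,g_2)$ arbitrarily close to the identity that generate a dense subgroup of $G_0$ \cite{Kur51}. Let $\rho=\rho_{g_1,g_2}$ for such a pair.

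The kernel of $\rho$ contains $\Lambda_k\cap N$, so it is an infinite normal subgroup of $\Delta$. It is therefore Zariski dense in the simple group $G_0$. Thus the Zariski closure of $\Delta^\rho$ contains $G_0\times\{1\}$ and projects onto the second factor. This proves (3).
\end{proof}

\section{Proof of Theorem~\ref{none}}\label{last}

Mehdi--Olbrich \cite{MO26} studied the action below for two copies of $\mathrm{PSL}(2,\mathbb R)$. In that case continuous spectrum appears, together with infinitely many eigenvalues. We take instead $G_1=\mathrm{SL}(3,\mathbb C)$.

\begin{Fact}[Cowling \cite{Cow79}]\label{cowling}
There is $p<\infty$ such that every non-trivial irreducible unitary representation of $G_1$ has a dense subspace of vectors whose matrix coefficients lie in $L^p(G_1)$.
\end{Fact}

\begin{proof}[Proof of Theorem~\ref{none}]
Choose $r\geq\max\{2,p/2\}$. Let $L=G_1^r$ act on $X=G_1^r$ by
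\[
(g_1,\dots,g_r)\cdot(x_1,\dots,x_r)=\big(g_1x_1g_r^{-1},\dots,g_{r-1}x_{r-1}g_r^{-1},\,g_rx_r\big).
\]
This action is isometric and simply transitive. Let $\Gamma\subset L$ be a torsion-free irreducible cocompact lattice, which exists by \cite{BH78}. The orbit map of the identity identifies $X_\Gamma$ with $\Gamma\backslash L$.

For $i<r$, right translation in the $i$-th factor of $L$ moves only $x_i$. Right translation by the diagonal subgroup $D\cong G_1$ moves only $x_r$. In terms of the corresponding Casimir operators, it follows that
\[
\square=\Omega_1+\dots+\Omega_{r-1}+\Omega_D.
\]

The orthogonal complement of the constants in $L^2(\Gamma\backslash L)$ is a Hilbert sum of irreducible representations $U=\pi_1\otimes\dots\otimes\pi_r$. Since $\Gamma$ is irreducible, every $\pi_i$ is non-trivial. By Fact~\ref{cowling} and H\"older's inequality, a dense set of vectors of $U$ has square-integrable matrix coefficients on $D$. Hence $U|_D$ embeds in a multiple of $L^2(G_1)$.

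Suppose that a weak $L^2$-eigenfunction of $\square$ has a nonzero component in some $U$. The operators $\Omega_1,\dots,\Omega_{r-1}$ are scalar on $U$, so this component is a weak eigenvector of $\Omega_D$. Convolving it with an approximate identity on $D$, we obtain a nonzero smooth eigenvector of the Casimir operator in a multiple of $L^2(G_1)$.

This is impossible. The Plancherel measure of $G_1$ is absolutely continuous on each family of principal series, and on each family the Casimir eigenvalue is a non-constant polynomial in the continuous parameter. So every $L^2$-eigenfunction of $\square$ on $X_\Gamma$ is constant.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AFW15} Aschenbrenner M., Friedl S., Wilton H., \textit{3-manifold groups}, European Mathematical Society, Z\"urich, 2015.

\bibitem{BHW11} Bergeron N., Haglund F., Wise D.T., Hyperplane sections in arithmetic hyperbolic manifolds, \textit{J. Lond. Math. Soc.} \textbf{83} (2011), 431--448.

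\bibitem{BH78} Borel A., Harder G., Existence of discrete cocompact subgroups of reductive groups over local fields, \textit{J. Reine Angew. Math.} \textbf{298} (1978), 53--64.

\bibitem{Bug84} Bugaenko V.O., Groups of automorphisms of unimodular hyperbolic quadratic forms over the ring $\mathbb Z[(\sqrt5+1)/2]$, \textit{Moscow Univ. Math. Bull.} \textbf{39} (1984), 6--14.

\bibitem{Cow79} Cowling M., Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples, in \textit{Lecture Notes in Math.}, Vol.~739, Springer, Berlin, 1979, 132--178.

\bibitem{FJ80} Flensted-Jensen M., Discrete series for semisimple symmetric spaces, \textit{Ann. of Math.} \textbf{111} (1980), 253--311.

\bibitem{Ghy95} Ghys \'E., D\'eformations des structures complexes sur les espaces homog\`enes de $\mathrm{SL}(2,\mathbb C)$, \textit{J. Reine Angew. Math.} \textbf{468} (1995), 113--138.

\bibitem{HM79} Howe R.E., Moore C.C., Asymptotic properties of unitary representations, \textit{J. Funct. Anal.} \textbf{32} (1979), 72--96.

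\bibitem{Kan21} Kannaka K., Linear independence of generalized Poincar\'e series for anti-de Sitter 3-manifolds, \textit{SIGMA} \textbf{17} (2021), 042, arXiv:2005.03308.

\bibitem{KanKob25} Kannaka K., Kobayashi T., Zariski-dense deformations of standard discontinuous groups for pseudo-Riemannian homogeneous spaces, arXiv:2507.03476.

\bibitem{KK16} Kassel F., Kobayashi T., Poincar\'e series for non-Riemannian locally symmetric spaces, \textit{Adv. Math.} \textbf{287} (2016), 123--236, arXiv:1209.4075.

\bibitem{KK25} Kassel F., Kobayashi T., Spectral analysis on standard locally homogeneous spaces, arXiv:1912.12601.

\bibitem{Kob98} Kobayashi T., Deformation of compact Clifford--Klein forms of indefinite-Riemannian homogeneous manifolds, \textit{Math. Ann.} \textbf{310} (1998), 395--409.

\bibitem{Kob22} Kobayashi T., Conjectures on reductive homogeneous spaces, arXiv:2204.08854.

\bibitem{Kur51} Kuranishi M., On everywhere dense imbedding of free groups in Lie groups, \textit{Nagoya Math. J.} \textbf{2} (1951), 63--71.

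\bibitem{Lub96} Lubotzky A., Free quotients and the first Betti number of some hyperbolic manifolds, \textit{Transform. Groups} \textbf{1} (1996), 71--82.

\bibitem{MO84} Matsuki T., Oshima T., A description of discrete series for semisimple symmetric spaces, \textit{Adv. Stud. Pure Math.} \textbf{4} (1984), 331--390.

\bibitem{MO26} Mehdi S., Olbrich M., Harmonic analysis on compact standard quotients of non-Riemannian semisimple symmetric spaces, arXiv:2607.25528.

\bibitem{Mil76} Millson J.J., On the first Betti number of a constant negatively curved manifold, \textit{Ann. of Math.} \textbf{104} (1976), 235--247.

\bibitem{TW89} Tong Y.L., Wang S.P., Geometric realization of discrete series for semisimple symmetric spaces, \textit{Invent. Math.} \textbf{96} (1989), 425--458.

\bibitem{WS33} Weber C., Seifert H., Die beiden Dodekaederr\"aume, \textit{Math. Z.} \textbf{37} (1933), 237--253.

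\bibitem{Wei64} Weil A., Remarks on the cohomology of groups, \textit{Ann. of Math.} \textbf{80} (1964), 149--157.

\bibitem{Wol94} Wolpert S.A., Disappearance of cusp forms in special families, \textit{Ann. of Math.} \textbf{139} (1994), 239--291.

\end{thebibliography}
\end{document}
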